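\documentclass[12pt,a4paper]{amsart}

\usepackage{amsmath,amsfonts,amssymb}
\usepackage[hmargin=2cm,vmargin=2cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\mbZ}{\mathbb Z}
\newcommand{\mbQ}{\mathbb Q}
\newcommand{\mbR}{\mathbb R}
\newcommand{\mbC}{\mathbb C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\tL}{\widetilde{\mathcal L}}
\newcommand{\talpha}{\widetilde{\alpha}}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Pic}{Pic}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
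\numberwithin{equation}{section}

\begin{document}

\title{A Lefschetz theorem for strata of meromorphic differentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the homology of moduli spaces of meromorphic differentials with prescribed orders of zeros and poles, and with any number of residueless poles, in a range of degrees that does not depend on the genus. If $p$ poles have unconstrained residue, the differentials with a given framing form a submanifold of Teichm\"uller space that is acyclic in degrees at most $p-3$. Each component of the moduli space therefore has the homology of a framed mapping class group in these degrees. This is a special case of a theorem on $k$-differentials for all $k$, and on flat cone metrics and complex affine structures with arbitrary holonomy, in which $p$ is replaced by a combinatorial invariant of the orders. The range is optimal as a function of this invariant. We deduce a Lefschetz theorem for residue conditions, and we compute the stable rational cohomology and the rational Picard group of strata with many poles.
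\end{abstract}


\maketitle

\section{Introduction}

A stratum of meromorphic differentials of genus $0$, taken up to scale, is a copy of a moduli space of pointed rational curves, and its topology is well understood. In genus $g$, the existence of a meromorphic differential with given orders at the marked points imposes $g$ conditions on the pointed curve, and every pole required to be residueless imposes one more. The result is a subvariety $\cH_g(A;B)$ of the moduli space of curves, where $B$ lists the orders of the residueless poles and $A$ lists the remaining orders. These spaces occur in the boundary of compactified strata, and their intersection theory produces the KP hierarchy \cite{BRZ24}.

\medskip

Buryak and Rossi \cite{BR23} study the cases in which $\cH_g(A;B)$ is finite, where the only topological question is the number of points. In positive dimension the corresponding question is to find the homology. One would like a Lefschetz theorem saying that the defining conditions are invisible in low degrees. The classical theorem does not apply, because the ambient space is not compact and the conditions are not generic. The statement also needs a correction: a differential frames the complement of its zeros and poles, so the stratum must be compared with the group of mapping classes preserving that framing. Kontsevich and Zorich \cite{KZ97} conjectured that holomorphic strata are classifying spaces of groups akin to mapping class groups. Asphericity fails in general \cite{CHQY26}, so it is natural to ask up to which degree such a description holds.

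\medskip

We attach to $A$ an integer $d$, which we call its \emph{defect}. It is at least the number of poles listed in $A$. Our main result, Theorem~\ref{theorem:main}, says that the locus in Teichm\"uller space of differentials with a given framing is nonempty for $d\ge2$ and has the integral homology of a point in degrees at most $d-3$. The genus and the residueless poles play no role in this bound. The theorem also holds for $k$-differentials, where $d$ is at least half the number of orders not divisible by $k$. More generally, it holds for multivalued differentials with complex exponents and any holonomy, and so for the leaves of Veech's foliation \cite{Vee93}. The bound cannot be improved for any value of $d$. The finite sets of differentials of the second type in \cite{BR23} have $d=2$, and are the first instance of this.

\medskip

In Section~\ref{section:strata} we deduce that, for $d\ge3$, the components of a stratum correspond to orbits of framings, and that each component has the homology of a framed mapping class group in degrees at most $d-3$. Imposing the residue conditions does not change the homology in these degrees. Combined with a theorem of Randal-Williams \cite{RW14}, this gives the rational cohomology ring of the components of $\cH_g(A;B)$ in a stable range, as well as their rational Picard groups.

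\medskip

The closest earlier results concern Abelian differentials with many simple zeros. For these, Salter \cite{Sal25} identified the fundamental group with a framed mapping class group. Tosteson \cite{Tos26} proved a homological $h$-principle and computed the stable cohomology and the rational Picard group; see also Chen and Larson \cite{CL26}. Our theorem requires no simple zeros and allows residue conditions. The monodromy of non-hyperelliptic holomorphic strata of genus at least $5$ is due to Calderon and Salter \cite{CS23}. For connected components of strata with poles, with residue conditions, and of $k$-differentials, we refer to \cite{Boi15,Lee23,LW25,AA26}, and for a survey to \cite{CY26}. Our result has two limitations. It concerns homology and not homotopy groups, and it is vacuous for holomorphic Abelian differentials, whose defect is zero.

\medskip

The proof uses no compactification. By the Cayley trick, a system of equations can be replaced by a single function that is linear in a set of dual variables. Here the dual variable turns out to be a second differential $\alpha$, with no residues, and the function is a relative period of $\alpha$ up to local terms at the poles. We can thus work with the horizontal foliation of $\alpha$, even when the original differential is multivalued and defines no foliation. The function can be made negative by horizontal deformations, of the kind known as real rel (see e.g.\ \cite{MW14}), unless $\alpha$ has many horizontal saddle connections. Counting these gives Lemma~\ref{lemma:key}, from which the theorem follows.

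\medskip

\section{Main definitions}\label{section:definitions}

Let $\Sigma$ be a closed oriented surface of genus $g$ with distinct marked points $p_1,\ldots,p_n,q_1,\ldots,q_l$, where $n\ge1$, $l\ge0$ and $2g-2+n+l>0$. Let $\Sigma^\circ$ be the complement of the marked points. We denote by $\cT$ the Teichm\"uller space of the marked surface and by $\Gamma$ its pure mapping class group. Thus $\cT$ is contractible and $\cM_{g,n+l}=[\cT/\Gamma]$. The homology of a quotient stack means that of the homotopy quotient, and coefficients are integral unless indicated. We fix
$$
m=(m_1,\ldots,m_n)\in\mbC^n,\qquad c_1,\ldots,c_l\in\mbZ_{\ge2},\qquad \sum m_i-\sum c_j=2g-2.
$$
We exclude the case $g=l=0$, in which there are no conditions to impose.

\medskip

A \emph{multivalued differential} on $C\in\cT$ is a nowhere vanishing multivalued holomorphic $1$-form $\omega$ on $\Sigma^\circ$ whose branches differ by constant factors, and which equals a holomorphic unit times $z^{m_i}dz$ near $p_i$ and a holomorphic unit times $z^{-c_j}dz$ near $q_j$. We consider it up to scale. Every $C$ carries one. Indeed, take a nonzero meromorphic differential and multiply it by $\exp\int\zeta$, where $\zeta$ is a differential with simple poles whose residues correct the exponents. Any two multivalued differentials differ by a factor $\exp\int\zeta$ with $\zeta$ holomorphic. The branches of $\omega$ are single-valued near $q_j$, so the condition $\res_{q_j}\omega=0$ makes sense.

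\medskip

Let $T^\times\Sigma^\circ$ be the space of nonzero tangent vectors. A \emph{framing} is a class $\varphi\in H^1(T^\times\Sigma^\circ;\mbC)$ with value $1$ on the positive loop in a fiber, and with values $m_i+1$ and $1-c_j$ on the tangent lifts of small positive circles around $p_i$ and $q_j$. Framings form an affine space over $H^1(\Sigma;\mbC)$. Viewing $\omega$ as a multivalued function on $T^\times\Sigma^\circ$, we obtain the framing
$$
\varphi(\omega):=\left[\tfrac1{2\pi i}\,d\log\omega\right].
$$
It records the holonomy and the winding numbers of $\omega$. Multiplying $\omega$ by $\exp\int\zeta$ adds $\frac1{2\pi i}[\zeta]$ to $\varphi(\omega)$, so on a given curve $\omega$ is determined by its framing. Our object of study is
$$
\cL_\varphi:=\left\{C\in\cT\ \left|\ \text{there is $\omega$ on $C$ with $\varphi(\omega)=\varphi$ and $\res_{q_j}\omega=0$ for all $j$}\right.\right\}.
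$$
For $l=0$ these are the isoholonomic leaves of flat cone metrics (when $\varphi$ is real) and of complex affine structures, see \cite{Vee93,ABW23}.

\medskip

Suppose that $m_i=a_i/k$ with $k\ge1$ and $A=(a_1,\ldots,a_n)\in\mbZ^n$, and put $B=(-c_1,\ldots,-c_l)$. Let $\cH^k_g(A;B)\subset\cM_{g,n+l}$ be the locus of curves carrying a $k$-differential with divisor $\sum a_i[p_i]-k\sum c_j[q_j]$ whose local $k$-th roots have no residue at the points $q_j$. We do not require the $k$-differential to be primitive. For $k=1$ this is the space $\cH_g(A;B)$ of \cite{BR23}.

\medskip

Let $\Phi_k$ be the set of framings with values in $\frac1k\mbZ$. The power $\omega^k$ is single-valued exactly when $\varphi(\omega)\in\Phi_k$. A $k$-differential is determined up to scale by its divisor, and its framing is locally constant in families. Hence
\begin{equation}\label{eq:quotient}
\cH^k_g(A;B)=\bigsqcup_{[\varphi]\in\Phi_k/\Gamma}[\cL_\varphi/\Gamma_\varphi],
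\end{equation}
where the stabilizer $\Gamma_\varphi\subset\Gamma$ is the \emph{framed mapping class group}.

\medskip

Finally, let $r$ be the largest number of blocks in a partition $\{1,\ldots,n\}=I_1\sqcup\ldots\sqcup I_r$ into nonempty sets such that $\sum_{i\in I_a}m_i\in\mbZ_{\ge0}$ for every $a$. The partition with one block has this property. The \emph{defect} of $m$ is
$$
d:=n-r.
$$
It vanishes exactly when all $m_i$ are nonnegative integers.

\medskip

\begin{example}\label{example:poles}
Let the $m_i$ be real, and suppose that $p$ of them are negative. Every block contains an index with $m_i\ge0$, so $d\ge p$. For $\cH_g(A;B)$ the defect is therefore at least the number of poles with unconstrained residue.
\end{example}

\medskip

\begin{example}
An index with $m_i\notin\mbZ_{\ge0}$ cannot form a block by itself, so $d$ is at least half the number of such indices. A stratum of quadratic differentials with $2s$ singularities of odd order thus has $d\ge s$. For generic exponents we have $d=n-1$.
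\end{example}

\medskip

\begin{example}
Suppose that $k=1$, $l\ge1$ and all $a_i\ge0$, so that every pole is residueless. By the residue theorem, moving $-c_1$ from $B$ to $A$ does not change the space. Unless $(g,l)=(0,1)$, the defect after this move is the least number of zeros whose orders add up to at least $c_1$.
\end{example}

\medskip

\begin{example}\label{example:second type}
The differentials of the second type in \cite{BR23} have $g=0$, and $A$ consists of one zero and two poles, so $d=2$. In this case $\cH_0(A;B)$ has $l!\prod_j(c_j-1)$ points, see \cite[Theorem~4.1]{BR23} and the references there.
\end{example}

\medskip

\section{Differentials with a fixed framing}

Throughout this section the framing $\varphi$ is fixed.

\subsection{Residueless principal parts}

For $C\in\cT$, let $R_j$ be the set of principal parts at $q_j$, up to scale, of differentials with a residueless pole of order exactly $c=c_j$. In a local coordinate $z$, an element of $R_j$ has a unique representative
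\begin{equation}\label{eq:jets}
\rho_j=\exp\left(s_1z+\ldots+s_{c-1}z^{c-1}\right)\frac{dz}{z^c}.
\end{equation}
The residue of this germ has the form $s_{c-1}+\Pi_c(s_1,\ldots,s_{c-2})$ for a polynomial $\Pi_c$. So $R_j\cong\mbC^{c-2}$, with coordinates $s_1,\ldots,s_{c-2}$, and $s_{c-1}=-\Pi_c$ on $R_j$.

\begin{lemma}\label{lemma:quadratic}
A polynomial automorphism of $\mbC^{c-2}$ transforms $\Pi_c$ into a nondegenerate quadratic form.
\end{lemma}
\begin{proof}
Give $s_i$ weight $i$. Then $\Pi_c$ is homogeneous of weight $c-1$, and its quadratic part is $\frac12\sum_{i=1}^{c-2}s_is_{c-1-i}$. Call $s_i$ \emph{upper} if $2i>c-1$. A monomial of $\Pi_c$ has degree at most one in the upper variables, so
$$
\Pi_c=\sum_{1\le i<(c-1)/2}s_{c-1-i}v_i+\Pi',
$$
where $v_i-s_i$ is a polynomial of weight $i$ in $s_1,\ldots,s_{i-1}$, and $\Pi'$ contains no upper variable. Take the $v_i$ as coordinates in place of the $s_i$ with $2i<c-1$. Modulo the $v_i$, the polynomial $\Pi'$ equals $\Pi'':=\frac12s_{(c-1)/2}^2$ if $c$ is odd, and $\Pi'':=0$ if $c$ is even. Write $\Pi'=\Pi''+\sum g_iv_i$, where the $g_i$ contain no upper variable, and replace the upper variables by $u_i:=s_{c-1-i}+g_i$. Then $\Pi_c=\sum u_iv_i+\Pi''$.
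\end{proof}

\medskip

Let $X\to\cT$ be the holomorphic fiber bundle with fiber $R:=R_1\times\ldots\times R_l$. Its total space is contractible. We write its points as $(C,\rho)$.

\medskip

\subsection{The dual differential}

Let $E_C$ be the space of meromorphic differentials on $C$ that are holomorphic outside the points $q_j$ and have, at each $q_j$, zero residue and a pole of order at most $c_j$. These spaces form a holomorphic vector bundle $E\to\cT$ of rank
$$
h:=g+\sum(c_j-1)\ge1.
$$
Let $V\subset E$ be the complement of the zero section, and let $W:=X\times_{\cT}V$. Then $W$ is homotopy equivalent to $S^{2h-1}$, and
\begin{equation}\label{eq:dimensions}
\dim_\mbC X=2g-3+n+h,\qquad \dim_\mbR W=4g-6+2n+4h.
\end{equation}

\medskip

For $(C,\alpha)\in V$, let $Z\subset\Sigma$ consist of all marked points and all zeros of $\alpha$. Choose a meromorphic primitive $F$ of $\alpha$ on small disjoint disks around the points of $Z$, vanishing at those points that are not poles of $\alpha$. Let $\chi$ be a smooth function supported in the disks and equal to $1$ near $Z$, and put
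$$
\talpha:=\alpha-d(\chi F).
$$
This is a closed form with compact support in $\Sigma\setminus Z$, and its class in $H^1(\Sigma;\mbC)$ is given by the periods of $\alpha$. If $\zeta$ is a meromorphic differential with poles in $Z$, then $\zeta\wedge\talpha=d(\chi F\zeta)$ outside $Z$. Stokes' theorem gives the classical reciprocity law
\begin{equation}\label{eq:reciprocity}
\frac1{2\pi i}\int_\Sigma\zeta\wedge\talpha=-\sum_{z\in Z}\res_z(F\zeta).
\end{equation}

\medskip

For $w=(C,\rho,\alpha)\in W$, choose any multivalued differential $\omega$ on $C$ and define
\begin{equation}\label{eq:definition of l}
\ell(w):=\int_\Sigma\big(\varphi-\varphi(\omega)\big)\wedge\talpha+\sum_{j=1}^l\res_{q_j}\left(F\,d\log\frac{\rho_j}{\omega}\right).
\end{equation}
The form $d\log(\rho_j/\omega)$ is holomorphic at $q_j$ and is well defined modulo $z^{c_j-1}dz$. Since $F$ has a pole of order at most $c_j-1$, the residues are well defined.

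\begin{lemma}\label{lemma:l}
The number $\ell(w)$ does not depend on $\omega$. As a linear function of $\alpha$, it defines a holomorphic section of the pull-back of $E^*$ to $X$. The projection $X\to\cT$ embeds the zero locus $\tL$ of this section as a closed analytic subset of $\cT$, and the image is $\cL_\varphi$.
\end{lemma}
\begin{proof}
Let $J_j$ be the space of germs of holomorphic differentials at $q_j$ modulo $z^{c_j-1}dz$. Formula~\eqref{eq:definition of l} is the pairing of $\alpha$ with the vector
$$
v:=\Big(\varphi-\varphi(\omega),\ \big(d\log(\rho_j/\omega)\big)_j\Big)\in U:=H^1(\Sigma;\mbC)\oplus\bigoplus_jJ_j.
$$
Let $U_0\subset U$ be the $g$-dimensional space of vectors $\big(\frac1{2\pi i}[\zeta],(\zeta)_j\big)$ with $\zeta$ holomorphic on $C$. Changing $\omega$ changes $v$ by an arbitrary element of $U_0$. By \eqref{eq:reciprocity}, $U_0$ annihilates $E_C$, which proves the first claim. Since $\omega$ can locally be chosen to depend holomorphically on $C$, the section is holomorphic.

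\medskip

The map $E_C\to U^*$ is injective, because a differential with no poles and no periods is zero. As $\dim U=g+h$, the annihilator of $E_C$ is exactly $U_0$. So $(C,\rho)\in\tL$ if and only if $v=0$ for some $\omega$, that is, if and only if some $\omega$ has framing $\varphi$ and principal parts $\rho_j$ up to scale. Hence $\tL\to\cL_\varphi$ is bijective.

\medskip

Now normalize $\omega$ by requiring that $\varphi-\varphi(\omega)$ vanish on the $a$-cycles of a symplectic basis. Then $\omega$ depends holomorphically on $C$, and $\cL_\varphi$ is cut out by the $b$-periods of $\varphi-\varphi(\omega)$ and the residues of $\omega$. The coefficients $s_1,\ldots,s_{c_j-2}$ of $\omega$ at the points $q_j$ give local holomorphic sections of $X\to\cT$ whose graphs contain $\tL$. This proves the last claim.
\end{proof}

\medskip

The differential $\alpha$ also has a class $\varphi(\alpha)=[\frac1{2\pi i}d\log\alpha]$, defined on $T^\times(\Sigma\setminus Z)$. The difference $\beta:=\varphi-\varphi(\alpha)$ vanishes on the fibers, so it lies in $H^1(\Sigma\setminus Z;\mbC)$. Its value on a small positive circle around $z\in Z$ is the \emph{charge}
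$$
\nu(z):=m_z-\ord_z\alpha,
$$
where $m_{p_i}:=m_i$, $m_{q_j}:=-c_j$, and $m_z:=0$ at unmarked points. Apply \eqref{eq:reciprocity} to $\zeta=d\log(\omega/\alpha)$, for which $\varphi-\varphi(\omega)=\beta-\frac1{2\pi i}[\zeta]$. The poles of $\zeta$ are simple and $F$ vanishes at the points of $Z$ other than the $q_j$, so only the $q_j$ contribute residues. We obtain an expression without $\omega$:
\begin{equation}\label{eq:period formula}
\ell(w)=\int_\Sigma\beta\wedge\talpha+\sum_{j=1}^l\res_{q_j}\left(F\,d\log\frac{\rho_j}{\alpha}\right).
\end{equation}

\medskip

\subsection{Horizontal deformations}

Fix a smooth trivialization of the universal pointed curve over $\cT$, compatible with the markings. Each $C\in\cT$ is then a complex structure on $\Sigma$, depending smoothly on $C$. Conversely, a smooth family of complex structures on $\Sigma$ defines a smooth map to $\cT$, see \cite{EE69}.

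\medskip

We call a smooth function $f\colon\Sigma\to\mbR$ \emph{admissible} for $(C,\alpha)\in V$ if it is constant near each point of $Z$ and
$$
(\Re\alpha+df)\wedge\Im\alpha>0\quad\text{on $\Sigma\setminus Z$}.
$$
Admissible functions form a convex set containing $0$. For such an $f$ there is a unique complex structure $C^f$ on $\Sigma$ in which $\alpha+df$ has type $(1,0)$, and it agrees with $C$ near $Z$. Being closed, $\alpha+df$ is meromorphic on $C^f$. It has the same zeros and poles as $\alpha$, with the same germs there. So $w=(C,\rho,\alpha)$ and $f$ determine a point
$$
w^f:=(C^f,\rho,\alpha+df)\in W.
$$

\begin{lemma}\label{lemma:variation}
We have $\displaystyle\ell(w^f)=\ell(w)+\sum_{z\in Z}\nu(z)f(z)$.
\end{lemma}
\begin{proof}
For $0\le t\le1$, the form $\alpha+t\,df$ is a nowhere vanishing function on $T^\times(\Sigma\setminus Z)$, so $\beta$ does not change. The residues in \eqref{eq:period formula} do not change either, since they depend only on germs at the $q_j$. If the disks are small enough, $\talpha$ is replaced by $\talpha+df$. Representing $\beta$ by a closed form, we have $\beta\wedge df=-d(f\beta)$, and Stokes' theorem gives $\int_\Sigma\beta\wedge df=\sum\nu(z)f(z)$.
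\end{proof}

\medskip

\subsection{The main result}

\begin{theorem}\label{theorem:main}
Let $g$, $m_1,\ldots,m_n$ and $c_1,\ldots,c_l$ be as in Section~\ref{section:definitions}, let $d$ be the defect of $m$, and let $\varphi$ be any framing.
\begin{enumerate}
\item If $d\ge2$, then $\cL_\varphi$ is a nonempty closed complex submanifold of $\cT$ of dimension $2g-3+n$.

\smallskip

\item If $d\ge3$, then $\cL_\varphi$ is connected and $H_j(\cL_\varphi;\mbZ)=0$ for $1\le j\le d-3$.
\end{enumerate}
\end{theorem}
\begin{proof}
We first check that the section of Lemma~\ref{lemma:l} is transverse to zero. (For $l=0$, smoothness goes back to \cite{Vee93}.) Let $(C,\rho)\in\tL$ and $w=(C,\rho,\alpha)\in W$. Since $d>0$, some $m_i$ is not a nonnegative integer, and then $\nu(p_i)\ne0$. Take a small bump function $f$ that is a nonzero constant near $p_i$ and vanishes near the other points of $Z$. By Lemma~\ref{lemma:variation}, $\ell$ has nonzero derivative along the curve $t\mapsto w^{tf}$. As the section vanishes at $(C,\rho)$, this derivative is the pairing of $\alpha$ with a vector in the image of the differential of the section. So no nonzero $\alpha$ annihilates that image, and the differential is surjective.

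\medskip

Thus $\tL\cong\cL_\varphi$ is a complex submanifold of $X$ of codimension $h$, so far possibly empty, and its dimension is given by \eqref{eq:dimensions}. Since $X$ is contractible, the Thom isomorphism gives
\begin{equation}\label{eq:Thom}
H_j(\cL_\varphi)\cong H_{j+2h}(X,X\setminus\tL)\cong H_{j+2h-1}(X\setminus\tL),\qquad j\ge0.
\end{equation}

\medskip

Choose $\lambda\in\mbC^*$ such that $\Re(\lambda\nu)\ne0$ for every nonzero $\nu$ in the countable group $\mbZ+\sum\mbZ m_i$. For real exponents one can take $\lambda=1$. Put
$$
W^-:=\{w\in W\mid\Re(\lambda\ell(w))<0\}.
$$

\begin{lemma}\label{lemma:key}
We have $H_i(W,W^-)=0$ for $i\le2h+d-3$.
\end{lemma}
\begin{proof}
This occupies Section~\ref{section:proof of lemma}.
\end{proof}

\medskip

The projection of $W^-$ to $X$ has image $X\setminus\tL$, and over this image it is a bundle of open half-spaces. So $W^-\simeq X\setminus\tL$. Together with \eqref{eq:Thom}, the inclusion $W^-\subset W$ gives maps
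$$
H_j(\cL_\varphi)\cong H_{j+2h-1}(W^-)\longrightarrow H_{j+2h-1}(W)\cong H_{j+2h-1}(S^{2h-1}).
$$
By Lemma~\ref{lemma:key}, they are bijective for $0\le j\le d-3$ and surjective for $0\le j\le d-2$. The group on the right is $\mbZ$ for $j=0$ and vanishes for $j>0$. Both parts follow.
\end{proof}

\medskip

The next proposition shows that the bound $d-3$ is optimal for every $d\ge2$. It applies, for instance, to $\cH_0(A;B)$ with one zero, $d$ unconstrained poles and $B$ nonempty. Example~\ref{example:second type} is the case $d=2$.

\begin{proposition}
Suppose that $g=0$, $l\ge1$ and $d=n-1\ge2$. Then the reduced homology group $\widetilde H_{d-2}(\cL_\varphi)$ is nonzero.
\end{proposition}
\begin{proof}
In genus $0$ the framing is unique, so $\cL_\varphi$ is the preimage of a closed submanifold $\cH\subset\cM_{0,n+l}$ in the universal cover $\cT$. If $\widetilde H_{d-2}(\cL_\varphi)$ were zero, then Theorem~\ref{theorem:main} and the spectral sequence of the covering would make $H_{d-1}(\cH)\to H_{d-1}(\cM_{0,n+l})$ surjective. The first group vanishes, because $\cH$ is Stein of dimension $d-2$. The second does not, because $\cM_{0,n+l}$ has Poincar\'e polynomial $\prod_{i=2}^{n+l-2}(1+it)$, of degree $n+l-3\ge d-1$.
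\end{proof}

\medskip

\section{The homology of strata}\label{section:strata}

We now specialize to the algebraic case. The defect of $\cH^k_g(A;B)$ means the defect of $m=A/k$.

\begin{theorem}\label{theorem:strata}
Suppose that $\cH^k_g(A;B)$ has defect $d\ge3$.
\begin{enumerate}
\item The framing gives a bijection between the connected components of $\cH^k_g(A;B)$ and the orbits of $\Gamma$ on $\Phi_k$. If the component $\cH$ corresponds to $\varphi$, the image of its orbifold fundamental group in $\Gamma$ is $\Gamma_\varphi$.

\smallskip

\item For every $\Gamma_\varphi$-module $M$, the map $H_j(\cH;M)\to H_j(\Gamma_\varphi;M)$ is bijective for $j\le d-3$ and surjective for $j=d-2$.

\smallskip

\item The inclusion of $\cH^k_g(A;B)$ into the stratum with the same orders and no residue conditions induces a bijection on $H_j$ for $j\le d-3$ and a surjection for $j=d-2$.
\end{enumerate}
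\end{theorem}
\begin{proof}
By Theorem~\ref{theorem:main}, every $\cL_\varphi$ is nonempty and connected. So the terms of \eqref{eq:quotient} are the connected components, and each fits into a fibration $\cL_\varphi\to\cH\to B\Gamma_\varphi$ with connected fiber. This proves (1). By the universal coefficient theorem, $\widetilde H_j(\cL_\varphi;M)=0$ for $j\le d-3$, and the Serre spectral sequence gives (2).

\medskip

In (3) we may assume that $l\ge1$. For $g=0$ the larger stratum is $\cM_{0,n+l}\simeq B\Gamma$, and the claim is (2). For $g\ge1$, consider a partition of all $n+l$ exponents into blocks with sums in $\mbZ_{\ge0}$. Every block contains some $m_i$, and deleting the exponents $-c_j$ keeps the sums in $\mbZ_{\ge0}$. So there are at most $r$ blocks, and the larger stratum has defect at least $d+1$. The two strata have the same framings, and it remains to apply (1) and (2) to both.
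\end{proof}

\medskip

\begin{remark}
Part (1) can fail for $d=2$ in every genus $g\ge3$. The stratum with orders $(2g,-1,-1)$ has three components \cite{Boi15}, while its framings form at most two orbits \cite[Section~2]{RW14}.
\end{remark}

\medskip

\begin{example}
In genus $0$ the proof of (2) works for all complex exponents. If all $c_j$ equal $2$, the residue conditions are the Stieltjes, or Bethe ansatz, equations
$$
\sum_{i=1}^n\frac{m_i}{q_j-p_i}=\sum_{j'\ne j}\frac2{q_j-q_{j'}},\qquad j=1,\ldots,l.
$$
For $d\ge3$ their solutions thus form a smooth irreducible subvariety of $\cM_{0,n+l}$. Its Betti numbers in degrees at most $d-3$ are the coefficients of $\prod_{i=2}^{n+l-2}(1+it)$.
\end{example}

\medskip

For $k=1$ we can make Theorem~\ref{theorem:strata} explicit. Let $\cM^{\mathrm{fr}}_{g,N}$ be the moduli space of surfaces of genus $g\ge2$ with $N\ge1$ boundary components and a trivialization of the tangent bundle that is prescribed on the boundary. We use the following result of Randal-Williams \cite[Sections~1.1 and~2]{RW14}: if this space is nonempty, it has two connected components, and
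\begin{equation}\label{eq:RW}
H_j(\cM^{\mathrm{fr}}_{g,N};\mbQ)=0\quad\text{for }1\le j\le\frac{g-4}3.
\end{equation}
On $\cH_g(A;B)$, let $\eta$ be the first Chern class of the line bundle spanned by the differential $\omega$, and let $\psi_i$ be that of the cotangent line at $p_i$. Let $p_1,\ldots,p_\sigma$ be the simple poles, and put
$$
\theta_i:=\left[\frac1{2\pi\sqrt{-1}}\,d\log\frac{\res_{p_i}\omega}{\res_{p_1}\omega}\right]\in H^1(\cH_g(A;B)),\qquad 2\le i\le\sigma.
$$

\begin{theorem}\label{theorem:stable}
Let $\cH$ be a connected component of $\cH_g(A;B)$, of defect $d$. In degrees at most $\min\left(d-3,\frac{g-4}3\right)$, the ring $H^*(\cH;\mbQ)$ coincides with
$$
\mbQ[\eta]\quad\text{if $\sigma=0$},\qquad\qquad \mbQ[\psi_1,\ldots,\psi_\sigma]\otimes{\textstyle\bigwedge}(\theta_2,\ldots,\theta_\sigma)\quad\text{if $\sigma\ge1$}.
$$
If $d\ge5$ and $g\ge10$, then $\Pic(\cH)\otimes\mbQ$ has the basis $\eta$ in the first case and the basis $\psi_1,\ldots,\psi_\sigma$ in the second.
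\end{theorem}
\begin{proof}
Put $N:=n+l$. Denote all the marked points by $x_1,\ldots,x_N$ and the orders by $a_1,\ldots,a_N$. Let $\cF$ be the classifying space of pointed curves $C$ together with a complex line $\Lambda$ and an isomorphism of $C^\infty$ line bundles $\Lambda\times C\cong K_C(-\sum a_ix_i)$. For a fixed $C$, these data amount to a nowhere vanishing smooth section up to scale. Such sections form a torsor over $C^\infty(\Sigma,\mbC^*)/\mbC^*$, whose components are contractible, and the framing identifies the set of components with $\Phi_1$. So $\cF\simeq\bigsqcup_{[\varphi]}B\Gamma_\varphi$. By Theorem~\ref{theorem:strata}, the map from $\cH$ to the corresponding component $\cF_0$, given by $\Lambda=\mbC\omega$, is a cohomology isomorphism in degrees at most $d-3$.

\medskip

Restriction to $x_i$ gives an isomorphism $\Lambda\cong\Lambda_i^{\otimes(a_i+1)}$, where $\Lambda_i:=T^*_{x_i}C$. This defines a map $\cF\to Y$ to the classifying space of lines $\Lambda,\Lambda_1,\ldots,\Lambda_N$ with such isomorphisms. Its homotopy fiber classifies curves with a nonzero tangent vector at each $x_i$ and a smooth $(1,0)$-form that vanishes nowhere outside the marked points and has leading term $z^{a_i}dz$ at $x_i$. Removing small disks around the marked points identifies this fiber with $\cM^{\mathrm{fr}}_{g,N}$. So $\cF_0\to Y$ lifts to a connected cover $Y'\to Y$ of degree at most $2$ in such a way that the homotopy fiber is one component of $\cM^{\mathrm{fr}}_{g,N}$. By \eqref{eq:RW}, the map $H^j(Y';\mbQ)\to H^j(\cF_0;\mbQ)$ is bijective for $j\le\frac{g-4}3$.

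\medskip

The space $Y$ is the homotopy quotient of $(\mbC^*)^N$ by $(\mbC^*)^{N+1}$, where $(t,t_1,\ldots,t_N)$ multiplies the $i$-th coordinate by $t^{-1}t_i^{a_i+1}$. Hence, for some finite abelian group $\Delta$,
$$
Y\simeq B\mbC^*\times B\Delta\quad\text{if $\sigma=0$},\qquad\qquad Y\simeq(S^1)^{\sigma-1}\times B(\mbC^*)^\sigma\times B\Delta\quad\text{if $\sigma\ge1$}.
$$
Its rational cohomology is freely generated by classes that pull back to $\eta$ in the first case, and to the $\theta_i$ and $\psi_1,\ldots,\psi_\sigma$ in the second. Passing to a connected finite cover does not change it. This proves the first claim.

\medskip

For the second claim, write $\cH=[P/\Theta]$ with $P$ a smooth quasi-projective variety and $\Theta$ a finite group, and let $\overline P$ be a smooth projective equivariant compactification. The classes $\theta_i$ come from invertible functions, so $H^1(\cH;\mbQ)$ is pure of weight $2$, and $H^1(\overline P;\mbQ)^\Theta=0$. An element of $\Pic(\cH)\otimes\mbQ=(\Pic(P)\otimes\mbQ)^\Theta$ with zero Chern class is the restriction of an element of $\Pic^0(\overline P)\otimes\mbQ$. After averaging, this element is $\Theta$-invariant, and therefore zero. So $\Pic(\cH)\otimes\mbQ$ embeds into the weight $2$ part of $H^2(\cH;\mbQ)$. The products $\theta_i\theta_j$ have weight $4$, so by the first claim this part has the stated basis.
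\end{proof}

\medskip

\section{Proof of Lemma~\ref{lemma:key}}\label{section:proof of lemma}

\subsection{The horizontal graph}

Let $(C,\alpha)\in V$, and let $Z_0\subset Z$ be the set of points that are not poles of $\alpha$. The form $\alpha$ defines a flat metric with cone points in $Z_0$, and its poles are at infinite distance. In flat coordinates, where $\alpha=dx+i\,dy$, the inequality in the definition of admissibility reads $\partial f/\partial x>-1$.

\medskip

Finitely many horizontal rays start at each point of $Z_0$; we count both leftward and rightward ones. Such a ray either reaches $Z_0$ after a finite distance, and is then a horizontal saddle connection, or it continues forever. The \emph{horizontal graph} of $\alpha$ is the finite graph with vertex set $Z_0$ whose edges are the horizontal saddle connections.

\begin{lemma}\label{lemma:shift}
Let $K$ be a connected component of the horizontal graph and let $t\in\mbR$. There is an admissible function equal to $t$ at the vertices of $K$ and to $0$ at all other points of $Z$.
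\end{lemma}
\begin{proof}
Add to $K$ the initial segment of length $|t|+2$ of every infinite horizontal ray starting at one of its vertices. These segments are embedded, and away from their starting points they are disjoint from each other and from the horizontal graph. Indeed, two distinct rays through a point outside $Z_0$ run in opposite directions, and so form a saddle connection. We obtain a compact graph $K'\subset\Sigma$.

\medskip

Let $O$ be a regular neighborhood of $K'$ made of small disks around the vertices of $K$ and thin horizontal rectangles along the edges and the added segments. We choose it to contain no other point of $Z$. Since $\Im\alpha$ restricts to zero on $K'$, it has a primitive $y$ on $O$ that vanishes on $K'$. In each disk the set $\{y=0\}$ is the union of the horizontal rays, and each of these continues into a rectangle.

\medskip

Define a smooth function $f_0$ on $O$ as follows. It equals $t$ on the disks and on the rectangles along the edges of $K$. On the rectangle along an added segment it depends only on $x$, equals $t$ near the disk, vanishes near the free end, and satisfies $|\partial f_0/\partial x|<1$. The segments are long enough for this. Let $\chi_0\colon\mbR\to[0,1]$ be a cut-off function equal to $1$ near $0$. If its support is small enough, then $f:=\chi_0(y)f_0$ has compact support in $O$. Its extension by zero has the required values and satisfies $|\partial f/\partial x|<1$.
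\end{proof}

\medskip

\begin{lemma}\label{lemma:components}
If the charges of the vertices add up to zero in every connected component of the horizontal graph, then the graph has at most $r$ components.
\end{lemma}
\begin{proof}
All the points $p_i$ are vertices. Any other vertex is either an unmarked zero of $\alpha$ or a point $q_j$ at which $\alpha$ is holomorphic, and its charge is a negative integer. So every component contains some $p_i$. Since $\nu(p_i)=m_i-\ord_{p_i}\alpha$ with $\ord_{p_i}\alpha\ge0$, the sum of the $m_i$ over the points $p_i$ of a component is a nonnegative integer. The components therefore give a partition of the kind considered in the definition of $r$.
\end{proof}

\medskip

\subsection{A bound on cohomology with compact supports}

We use sheaf cohomology with compact supports and covering dimension, for which we refer to \cite{Bre97}.

\begin{lemma}\label{lemma:dimension}
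Let $\pi\colon D\to S$ be a continuous map of locally compact separable metrizable spaces. Suppose that $\pi(D)$ is contained in a countable union of compact sets of dimension at most $a$, and that $H^j_c(\pi^{-1}(s))=0$ for all $s\in S$ and $j>b$. Then $H^j_c(D)=0$ for $j>a+b$.
\end{lemma}
\begin{proof}
The sheaf $R^j\pi_!\mbZ$ has stalks $H^j_c(\pi^{-1}(s))$. By the Leray spectral sequence, it suffices to show that a sheaf on $S$ whose stalks vanish outside $\pi(D)$ has no cohomology with compact supports in degrees above $a$.

\medskip

Such a sheaf is the filtered union of its subsheaves generated by finitely many local sections, and $H^*_c$ commutes with filtered colimits. Each of these subsheaves has a finite filtration whose quotients are generated by a single section over an open set. Such a quotient is the extension by zero of its restriction to the support of that section. The support is locally closed in $S$ and is contained in $\pi(D)$, so it has dimension at most $a$ by the countable sum theorem. The claim follows.
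\end{proof}

\medskip

\subsection{Proof of Lemma~\ref{lemma:key}}

Let $G\subset W$ be the set of points $w$ for which $w^f\in W^-$ for some admissible $f$. By Lemma~\ref{lemma:variation}, this condition reads
\begin{equation}\label{eq:good}
\Re(\lambda\ell(w))+\sum_{z\in Z}\Re(\lambda\nu(z))f(z)<0.
\end{equation}
Taking $f=0$, we see that $W^-\subset G$. We will push $G$ into $W^-$, and then bound the size of its complement.

\medskip

Suppose that $f$ is admissible and satisfies \eqref{eq:good} at $w_0$. Choose small disks around the points of $Z$ on whose closures $f$ is constant. For $w$ close to $w_0$, all zeros and poles of the corresponding differential lie in these disks. By the argument principle the total charge in each disk is the same as for $w_0$, so the sum in \eqref{eq:good} does not change. The admissibility inequality persists on the compact complement of the disks. Thus $f$ is admissible and satisfies \eqref{eq:good} on a neighborhood of $w_0$, and $G$ is open.

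\medskip

Both conditions on $f$ are convex. A partition of unity therefore gives functions $f_w$, depending smoothly on $w\in G$, such that $f_w$ is admissible and satisfies \eqref{eq:good} at $w$. Locally in $w$, these functions are constant on fixed disks containing $Z$, so the complex structures $C^{tf_w}$ form a smooth family. We obtain a homotopy
$$
G\times[0,1]\to W,\qquad (w,t)\mapsto w^{tf_w},
$$
from the inclusion to a map with values in $W^-$. The function $\Re(\lambda\ell)$ is affine in $t$, so points of $W^-$ stay in $W^-$. Hence the map $H_i(G,W^-)\to H_i(W,W^-)$ is zero. Put $D:=W\setminus G$. The exact sequence of the triple and Poincar\'e--Alexander duality give an injection
$$
H_i(W,W^-)\hookrightarrow H_i(W,G)\cong H_c^{\dim_\mbR W-i}(D).
$$
By \eqref{eq:dimensions}, we have $\dim_\mbR W-(2h+d-2)=4g-4+n+r+2h$. So it remains to prove that
\begin{equation}\label{eq:goal}
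H^j_c(D)=0\quad\text{for }j>4g-4+n+r+2h.
\end{equation}

\medskip

The total order of the poles of $\alpha$ is a lower semicontinuous function on $V$. On each of its level sets, the number $N:=|Z_0|$ is lower semicontinuous. This gives a finite filtration of $V$ by closed subsets, on whose successive differences the orders of all zeros and poles are locally constant. Let $S$ be a connected component of such a difference, and let $D_S$ be the preimage of $S$ in $D$. By the long exact sequences for cohomology with compact supports, it suffices to prove \eqref{eq:goal} for each $D_S$. We apply Lemma~\ref{lemma:dimension} to the projection $D_S\to S$.

\medskip

\emph{The image.} The space $S$ is a component of a stratum of residueless differentials with marked points. It is a complex manifold of dimension $2g+N-1$, with local coordinates given by the class of $\alpha$ in $H^1(\Sigma,Z_0;\mbC)$. These are the usual period coordinates (see \cite[Section~2]{BCGGM19}), restricted to the linear subspace where the residues vanish.

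\medskip

Let $(C,\rho,\alpha)\in D_S$. Suppose that some component $K$ of the horizontal graph had total charge $\nu\ne0$. Then $\Re(\lambda\nu)\ne0$ by the choice of $\lambda$, and Lemma~\ref{lemma:shift} with a suitable $t$ would give a solution of \eqref{eq:good}. So all total charges vanish, and by Lemma~\ref{lemma:components} the graph has at most $r$ components. It therefore contains a forest with $N-r$ edges. Their classes in $H_1(\Sigma,Z_0;\mbZ)$ are linearly independent, because their boundaries are, and the periods of $\alpha$ along them are real.

\medskip

There are countably many collections of such classes. In each period chart, the image of $D_S$ thus lies in countably many real linear subspaces of dimension
$$
a:=2(2g+N-1)-(N-r)=4g-2+N+r.
$$

\medskip

\emph{The fibers.} Admissibility and the sum in \eqref{eq:good} do not depend on $\rho$. So the fiber of $D_S$ over $(C,\alpha)$ is either empty or of the form
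$$
\{\rho\in R\mid\Re(\lambda\ell(C,\rho,\alpha))\ge\tau\},\qquad\tau\in\mbR.
$$
By \eqref{eq:period formula}, the restriction of $\ell$ to $R$ is, up to a constant, a sum of functions $\ell_j$ on the factors $R_j$. If $F=\sum_iF_iz^i$ at $q_j$, then in the notation of \eqref{eq:jets} we can take
$$
\ell_j=\sum_{i=1}^{c_j-1}iF_{-i}\,s_i.
$$
There are three cases.
\begin{enumerate}
\item If $\alpha$ is holomorphic at $q_j$, then $\ell_j=0$.

\smallskip

\item If $\alpha$ has a pole of order less than $c_j$, then $\ell_j$ is a nonzero linear function of the coordinates $s_1,\ldots,s_{c_j-2}$.

\smallskip

\item If $\alpha$ has a pole of order $c_j$, choose $z$ so that $F=z^{1-c_j}$. Then $\ell_j=-(c_j-1)\Pi_{c_j}$. By Lemma~\ref{lemma:quadratic}, this is a nondegenerate quadratic form in suitable global coordinates on $R_j$.
\end{enumerate}

\medskip

Suppose that case (2) occurs for some $j$. Then $\Re(\lambda\ell)$ is part of a global system of real coordinates on $R$, so every nonempty fiber is homeomorphic to a closed half-space. Its cohomology with compact supports vanishes in all degrees, and so does that of $D_S$.

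\medskip

Otherwise, let $J$ be the set of indices for which case (3) occurs, and put
$$
e:=\sum_{j\in J}(c_j-2),\qquad e':=\sum_{j\notin J}(c_j-2).
$$
The real part of a nondegenerate complex quadratic form on $\mbC^e$ has signature $(e,e)$. So a nonempty fiber is homeomorphic to
$$
\left\{(\xi,\xi',\xi'')\in\mbR^e\times\mbR^e\times\mbR^{2e'}\ \left|\ |\xi|^2-|\xi'|^2\ge\tau'\right.\right\}
$$
for some $\tau'\in\mbR$. Scaling $\xi'$ to zero is a proper deformation retraction of this set onto a closed subset of $\mbR^{e+2e'}$. The cohomology with compact supports of the fiber therefore vanishes in degrees above $b:=e+2e'$.

\medskip

In this situation $\alpha$ has $2g-2+\sum_{j\in J}c_j$ zeros counted with multiplicity, so
$$
N\le n+(l-|J|)+2g-2+\sum_{j\in J}c_j.
$$
We conclude that
\begin{align*}
a+b&\le6g-4+n+r+\sum_{j\in J}(2c_j-2)+\sum_{j\notin J}(2c_j-3)\\
&\le6g-4+n+r+2\sum_{j=1}^l(c_j-1)=4g-4+n+r+2h.
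\end{align*}
Lemma~\ref{lemma:dimension} now gives \eqref{eq:goal} for $D_S$. This proves Lemma~\ref{lemma:key}. \qed

\medskip

\begin{thebibliography}{BCGGM19}

\bibitem[AA26]{AA26} P. Apisa, J. Aygun. {\it Components of strata of $k$-differentials and their orbit closures}. arXiv:2604.26177.

\bibitem[ABW23]{ABW23} P. Apisa, M. Bainbridge, J. Wang. {\it Moduli spaces of complex affine and dilation surfaces}. J. Reine Angew. Math. 796 (2023).

\bibitem[BCGGM19]{BCGGM19} M. Bainbridge, D. Chen, Q. Gendron, S. Grushevsky, M. M\"oller. {\it Strata of $k$-differentials}. Algebr. Geom. 6 (2019).

\bibitem[Boi15]{Boi15} C. Boissy. {\it Connected components of the strata of the moduli space of meromorphic differentials}. Comment. Math. Helv. 90 (2015).

\bibitem[Bre97]{Bre97} G. E. Bredon. {\it Sheaf theory}. Second edition, Graduate Texts in Mathematics 170, Springer, 1997.

\bibitem[BR23]{BR23} A. Buryak, P. Rossi. {\it Counting meromorphic differentials on $\mathbb{CP}^1$}. arXiv preprint, April 2023.

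\bibitem[BRZ24]{BRZ24} A. Buryak, P. Rossi, D. Zvonkine. {\it Moduli spaces of residueless meromorphic differentials and the KP hierarchy}. Geom. Topol. 28 (2024).

\bibitem[CS23]{CS23} A. Calderon, N. Salter. {\it Framed mapping class groups and the monodromy of strata of Abelian differentials}. J. Eur. Math. Soc. 25 (2023).

\bibitem[CHQY26]{CHQY26} D. Chen, J. Huang, Y. Qiu, F. Yu. {\it Non-asphericity of strata of Abelian differentials: fundamental groups and Smith theory}. arXiv:2612.02401.

\bibitem[CL26]{CL26} D. Chen, H. Larson. {\it Independence of tautological classes and cohomological stability for strata of differentials}. arXiv:2603.23850.

\bibitem[CY26]{CY26} D. Chen, F. Yu. {\it An algebro-geometric perspective on the topology of moduli spaces of differentials}. arXiv:2601.13127.

\bibitem[EE69]{EE69} C. J. Earle, J. Eells. {\it A fibre bundle description of Teichm\"uller theory}. J. Differential Geom. 3 (1969).

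\bibitem[KZ97]{KZ97} M. Kontsevich, A. Zorich. {\it Lyapunov exponents and Hodge theory}. arXiv:hep-th/9701164.

\bibitem[Lee23]{Lee23} M. Lee. {\it Connected components of strata of residueless meromorphic differentials}. arXiv:2310.07775.

\bibitem[LW25]{LW25} M. Lee, Y. M. Wong. {\it Connected components of generalized strata of meromorphic differentials with residue conditions}. arXiv:2504.20165.

\bibitem[MW14]{MW14} Y. Minsky, B. Weiss. {\it Cohomology classes represented by measured foliations, and Mahler's question for interval exchanges}. Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014).

\bibitem[RW14]{RW14} O. Randal-Williams. {\it Homology of the moduli spaces and mapping class groups of framed, $r$-Spin and Pin surfaces}. J. Topol. 7 (2014); arXiv:1001.5366.

\bibitem[Sal25]{Sal25} N. Salter. {\it Fundamental groups of strata of abelian differentials of low codimension}. arXiv:2509.25357.

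\bibitem[Tos26]{Tos26} P. Tosteson. {\it Stable homology of strata of abelian differentials}. arXiv:2603.24563.

\bibitem[Vee93]{Vee93} W. A. Veech. {\it Flat surfaces}. Amer. J. Math. 115 (1993).

\end{thebibliography}

\end{document}
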